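\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fj}{\mathfrak{j}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}

\title[Free-by-cyclic groups]{Virtual bi-orderability and residual torsion-free nilpotence of free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely generated free-by-cyclic group has a finite-index subgroup that is residually torsion-free nilpotent, and hence bi-orderable. We also prove that the mapping torus of any automorphism of a virtually special hyperbolic group is virtually bi-orderable. The proofs adapt the method behind the Burau criterion of Johnson and Le. Their infinite cyclic cover is replaced by the cover associated to a Dehn filling.
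\end{abstract}

\maketitle

\section{Introduction}

A \emph{bi-order} on a group is a total order that is preserved by multiplication on either side, and a group that has one is \emph{bi-orderable}. A group is \emph{residually torsion-free nilpotent}, or \emph{RTFN}, if each non-trivial element survives in some torsion-free nilpotent quotient. Every RTFN group is bi-orderable. A group has a property \emph{virtually} if some finite-index subgroup has it.

Free groups are RTFN, but neither property passes to extensions. For orders, one has the following standard substitute.

\begin{prop}\label{prop:extension}
Let $K$ be a normal subgroup of $G$. If $G/K$ is bi-orderable and $K$ has a bi-order invariant under conjugation by $G$, then $G$ is bi-orderable.
\end{prop}

Boyer, Rolfsen and Wiest asked whether 3-manifold groups are virtually bi-orderable \cite[Question 1.10]{BRW05}. We study the corresponding question for the \emph{free-by-cyclic groups} $F\rtimes_\varphi\Z$, where $F$ is free of finite rank and $\varphi\in\Aut(F)$.

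\begin{quest}\label{quest:main}
Is every free-by-cyclic group virtually bi-orderable? Is every such group virtually RTFN?
\end{quest}

The stronger property is known in three main cases.
\begin{itemize}
\item If $\varphi$ is atoroidal, the group is hyperbolic \cite{Bri00} and virtually special \cite{HW15,Ago13}. It therefore virtually embeds in a right-angled Artin group, which is RTFN.
\item If $\varphi$ is induced by a homeomorphism of a surface with boundary, the group is again virtually special, by work of Wise and Przytycki--Wise; see \cite{AFW15}.
\item If $\varphi$ grows polynomially, some power acts unipotently on $H_1(F)$, and the mapping torus of that power is RTFN; see \cite{DHKT25}.
\end{itemize}
Perron and Rolfsen \cite{PR03} proved bi-orderability when all eigenvalues of $\varphi$ on $H_1(F)$ are real and positive. For arbitrary $\varphi$, the group is known to be virtually residually nilpotent \cite{BS09,AF13,BNB21}. That result uses quotients that are finite $p$-groups, which give no information about orders. To our knowledge, both parts of Question~\ref{quest:main} were open for automorphisms that mix exponential and polynomial growth. Our first result answers them.

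\begin{thm}\label{thm:main}
Let $F$ be a free group of finite rank and let $\varphi\in\Aut(F)$. Then $F\rtimes_\varphi\Z$ is virtually RTFN. In particular, it is virtually bi-orderable.
\end{thm}

\begin{cor}\label{cor:main}
\leavevmode
\begin{enumerate}
\item For every $\varphi\in\Aut(F)$, some positive power of $\varphi$ preserves a finite-index subgroup of $F$ together with a bi-order on it.
\item Let $G$ be a finitely generated group with a free normal subgroup, of any rank, whose quotient is $\Z$. Then $G$ is virtually RTFN. In particular, a single finite-index subgroup of $G$ is residually a finite $p$-group for every prime $p$.
\end{enumerate}
\end{cor}

For bi-orderability, the fiber need not be free.

\begin{thm}\label{thm:hyperbolic}
Let $H$ be a hyperbolic group that is virtually RTFN, for example a virtually special hyperbolic group. Then $H\rtimes_\varphi\Z$ is virtually bi-orderable for every $\varphi\in\Aut(H)$.
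\end{thm}

Our starting point is a theorem of Johnson and Le \cite{JL25}: a braid preserves a bi-order on the free group if all its Burau eigenvalues are positive in the field of Puiseux series. Building on \cite{PR03,CCR24}, they pass to a normal subgroup $K$ of infinite index and regard $H_1(K)$ as a module over the deck group. They test positivity in this module, and then use its tensor powers to reach every lower central quotient of $K$. We prove two criteria of this kind for general deck groups.

Let $K=\ast_{x\in X}N_x$ be a free product that is normal in $G$, and let $\Gamma=G/K$. We say that $\Gamma$ \emph{permutes the factors} if it acts on $X$ so that $gN_xg^{-1}$ is conjugate in $K$ to $N_{gx}$ for all $g\in G$ and $x\in X$. In this case $\Gamma$ permutes the summands of $H_1(K)=\bigoplus_x H_1(N_x)$ in the same way.

\begin{thm}\label{thm:order}
Let $K=\ast_{x\in X}N_x$ be normal in $G$, where each $N_x$ is finitely generated and RTFN, and let $\Gamma=G/K$ permute the factors. Suppose that
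\begin{enumerate}
\item $\Gamma$ is bi-orderable and preserves a total order on $X$;
\item for each $x$, the stabilizer of $x$ in $\Gamma$ acts on $H_1(N_x;\R)$, in some basis, by upper triangular matrices with positive diagonal entries.
\end{enumerate}
Then $G$ is bi-orderable.
\end{thm}

In the second criterion, unipotence takes the place of positivity. A \emph{unipotent} $\Gamma$-module is a finite-dimensional representation over $\Q$ that is upper unitriangular in some basis. A $\Q\Gamma$-module is \emph{residually unipotent} if every non-zero element has non-zero image under some homomorphism to a unipotent module. We say that $\Gamma$ has \emph{effaceable $H^2$} if, for every unipotent module $V$, every class in $H^2(\Gamma;V)$ is killed by some embedding of $V$ in a unipotent module. This is a unipotent version, in degree two, of Serre's goodness condition \cite[I.2.6]{Ser97}.

\begin{thm}\label{thm:nilpotent}
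Let $G=F\rtimes_\varphi\Z$ with $F$ free of finite rank, and let $K\leq F$ be normal in $G$. Suppose that
\begin{enumerate}
\item $\Gamma=G/K$ is RTFN and has effaceable $H^2$;
\item the $\Gamma$-module $H_1(K;\Q)$ is residually unipotent.
\end{enumerate}
Then $G$ is RTFN.
\end{thm}

We find $K$ by Dehn filling the polynomially growing subgroups. Such fillings were used by Dahmani, Hughes, Kudlinska and Touikan \cite{DHKT25} to prove that free-by-cyclic groups are conjugacy separable. Our problem requires one finite-index subgroup that works for all elements at once. For this reason we fix a single filling and analyze its kernel.

\subsection{Organization of the article}
Section~\ref{sec:example} describes the strategy in an example. Section~\ref{sec:prelim} contains the algebraic lemmas and the geometric results that we quote. The two criteria are proved in Section~\ref{sec:criteria} and applied in Section~\ref{sec:applications}. Section~\ref{sec:final} discusses the hypotheses and possible extensions.

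\section{A motivating example}\label{sec:example}

This section is not used in the proofs.

\subsection{An automorphism of mixed growth}
Let $F=A*B$, where $A=\langle a_1,a_2,a_3\rangle$ and $B=\langle b_1,b_2,b_3\rangle$ are free of rank three. Define $\varphi$ by
\[
a_1\mapsto a_1,\quad a_2\mapsto a_2a_1,\quad a_3\mapsto a_3a_1^2,\qquad
b_1\mapsto b_2,\quad b_2\mapsto b_3,\quad b_3\mapsto b_1b_2a_2,
\]
and let $G=F\rtimes_\varphi\langle t\rangle$. The subgroup $A\rtimes\langle t\rangle$ is Gersten's group. It has no proper semisimple action on a CAT(0) space \cite{Ger94}, so $G$ does not virtually embed in a right-angled Artin group.

The characteristic polynomial of $\varphi$ on $H_1(F)$ has the factor $\lambda^3-\lambda-1$. This cubic has a real root $\lambda_1>1$, two non-real roots $\lambda_2,\lambda_3$ inside the unit circle, and Galois group $S_3$. If $\lambda_2^k$ were real for some $k\geq1$, then $\lambda_2^k=\lambda_3^k$, and a Galois automorphism would give the impossible equality $\lambda_1^k=\lambda_3^k$. Eigenvalues persist in the homology of invariant finite-index subgroups. So the Perron--Rolfsen criterion fails for every power of $\varphi$ on every such subgroup.

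Now let $K$ be the normal closure of $A$. Then
\[
K=\mathop{\ast}_{b\in B} bAb^{-1},\qquad \Gamma=G/K=B\rtimes\langle t\rangle .
\]
The induced automorphism of $B$ is a standard atoroidal example, so $\Gamma$ is hyperbolic and virtually RTFN. The factors of $K$ are indexed by $\Gamma/\langle t\rangle$, and $H_1(K)$ is induced from the $\langle t\rangle$-module $H_1(A)$. On $H_1(A)$ the only eigenvalue of $t$ is $1$.

Moreover, $\langle t\rangle$ is the centralizer of $t$ in $\Gamma$. The index set is therefore a conjugacy class, and so it inherits an invariant order whenever $\Gamma$ is bi-orderable. Up to finite index, these are the hypotheses of Theorem~\ref{thm:order}.

\subsection{From the example to the general case}
In general the polynomially growing subgroups are not free factors. We will kill deep finite-index subgroups of them, and Dehn filling theory will provide the same picture.

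To obtain nilpotent quotients as well as orders, two more steps are needed. Homomorphisms from $H_1(K)$ to unipotent modules must be extended to representations of $G$, and the obstruction to doing so lies in $H^2(\Gamma)$. Then we must pass from $H_1(K)$ to the rest of the lower central series. Sections~\ref{subsec:cohomology} and~\ref{subsec:lie} prepare these two steps.

\section{Preliminaries}\label{sec:prelim}

\subsection{Residually torsion-free nilpotent groups}\label{subsec:rtfn}
Subgroups and free products of RTFN groups are RTFN \cite{Mal49}, and right-angled Artin groups are RTFN \cite{DuK92}. A finitely generated torsion-free nilpotent group has a faithful unipotent module \cite{Jen55}. Hence any finite subset of a finitely generated RTFN group is mapped injectively by some unipotent representation. Unipotent modules are closed under finite direct sums, extensions, subquotients, duals and tensor products.

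For a group $K$, let $K_m$ be the set of elements that have a positive power in the lower central term $\gamma_mK$. It is a fully invariant subgroup, and $K_m/K_{m+1}$ is torsion-free and central in $K/K_{m+1}$. The group $K$ is RTFN if and only if $\bigcap_mK_m=1$. Iterated commutators define a surjection
\begin{equation}\label{eq:tensor}
H_1(K;\R)^{\otimes m}\longrightarrow (K_m/K_{m+1})\otimes\R
\end{equation}
that commutes with all endomorphisms of $K$.

\subsection{Unipotent modules and second cohomology}\label{subsec:cohomology}

\begin{lem}\label{lem:linear}
Let $\langle s\rangle$ act linearly on finite-dimensional $\Q$-vector spaces $E$ and $W$, and diagonally on $E\otimes W$. Suppose that $w_0\in W$ is fixed by $s$ and that $w_0=(s-1)^kw$ for some $w\in W$ and $k\geq\dim E$. Then $E\otimes w_0\subset(s-1)(E\otimes W)$.
\end{lem}

\begin{proof}
Write $E=E_0\oplus E_1$, where $(s-1)^kE_0=0$ and $s-1$ is invertible on $E_1$. If $e=(s-1)e'$, then $e\otimes w_0=(s-1)(e'\otimes w_0)$. This handles $E_1$.

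Modulo $(s-1)(E\otimes W)$ we have $e\otimes sw'\equiv s^{-1}e\otimes w'$ for all $e$ and $w'$. Thus $e\otimes w_0\equiv(s^{-1}-1)^ke\otimes w=0$ for $e\in E_0$.
\end{proof}

\begin{prop}\label{prop:efface}
Let $\Gamma=S\rtimes\langle\tau\rangle$ with $\tau$ of infinite order, where $S$ is the free product of a free group of finite rank and finitely many closed aspherical surface groups $S_j$. If $\Gamma$ is RTFN, then it has effaceable $H^2$.
\end{prop}

\begin{proof}
Let $V$ be a unipotent $\Gamma$-module and let $\xi\in H^2(\Gamma;V)$.

We first kill the restriction of $\xi$ to $S$. Fix $j$ and a non-trivial orientation-preserving element $s\in S_j$. By Poincar\'e duality, $H^2(S_j;V)$ is a quotient of $V/(s-1)V$, naturally in $V$.

Let $U$ be a unipotent $\Gamma$-module of least dimension on which $s$ acts non-trivially, and let $u_0\neq0$ be a $\Gamma$-fixed vector. By minimality, $s$ acts trivially on $U/\Q u_0$. Hence $su=u+u_0$ for some $u\in U$. Take $k\geq\dim V$ and $W=\operatorname{Sym}^kU$. The vector
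\[
w_0=(s-1)^ku^k=k!\,u_0^k
\]
is non-zero and $\Gamma$-fixed. So $v\mapsto v\otimes w_0$ is an embedding $V\to V\otimes W$ of unipotent modules. By Lemma~\ref{lem:linear}, it induces zero on $H^2(S_j;-)$.

We do this for each $j$ in turn. Since $H^2(S;-)=\bigoplus_jH^2(S_j;-)$, we may now assume that $\xi$ restricts to zero on $S$. By the natural exact sequence
\[
0\longrightarrow H^1(S;V)/(\tau-1)H^1(S;V)\longrightarrow H^2(\Gamma;V)\longrightarrow H^2(S;V),
\]
the class $\xi$ comes from the finite-dimensional space $E=H^1(S;V)$.

Let $J$ be the module on which $S$ acts trivially and $\tau$ acts by one unipotent Jordan block of size $\dim E+1$. Tensoring with a non-zero fixed vector embeds $V$ in $V\otimes J$. We have $H^1(S;V\otimes J)=E\otimes J$ with the diagonal action of $\tau$. By Lemma~\ref{lem:linear}, this embedding kills $\xi$.
\end{proof}

\subsection{Free complete Lie algebras}\label{subsec:lie}
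A \emph{free complete Lie algebra} $\fl$ is the completion, with respect to degree, of a free Lie algebra of finite rank over $\Q$. We write $\fl_k$ for the ideal of series with no terms of degree less than $k$. Any lift of a basis of $\fl/\fl_2$ is a set of free topological generators, as one sees on the associated graded algebra.

The Baker--Campbell--Hausdorff formula makes $\fl$ into a group $\exp\fl$. Free topological generators of $\fl$ freely generate a free subgroup $Z$ of $\exp\fl$. This is the Magnus embedding: the lowest term of $g\in\gamma_mZ\setminus\gamma_{m+1}Z$ is its image under the injection $\gamma_mZ/\gamma_{m+1}Z\to H_1(Z;\Q)^{\otimes m}$. See \cite{Reu93} for this material.

The next lemma is a form of the theorem of Lubotzky and Magid that closed subgroups of free prounipotent groups are free \cite{LM82}. We include a proof.

\begin{lem}\label{lem:free}
Let $\fl$ be a free complete Lie algebra and let $\zeta_1,\dots,\zeta_n\in\fl$. Let $\theta$ be a Lie algebra homomorphism defined on $\fl$ that vanishes on some $\fl_k$. If the elements $\theta(\zeta_i)$ commute and are linearly independent, then the $\zeta_i$ freely generate a free subgroup of $\exp\fl$.
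\end{lem}

\begin{proof}
Let $\fs$ be the closed subalgebra generated by the $\zeta_i$, filtered by the ideals $\fs\cap\fl_k$. Its associated graded algebra is a graded subalgebra of a free Lie algebra. By the Shirshov--Witt theorem \cite[Chapter 2]{Reu93}, it is free on a set of homogeneous elements. Lift these to a set $Y\subset\fs$, and use their degrees as weights. There are finitely many elements of each weight.

Complete the free Lie algebra on $Y$ with respect to weight. Its map to $\fs$ is an isomorphism on associated graded algebras. Both sides are complete, so this map is a filtered isomorphism.

Consider the space of Lie homomorphisms $\fs\to\Q$ that vanish on some term of the filtration. It is the space of finitely supported functions on $Y$, so its dimension is $|Y|$. On the other hand, such a homomorphism is determined by its values on the $\zeta_i$. All values occur, because $\theta(\fs)$ is abelian with basis $\theta(\zeta_1),\dots,\theta(\zeta_n)$.

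Therefore $|Y|=n$, the algebra $\fs$ is free complete of rank $n$, and the $\zeta_i$ map to a basis of its abelianization. So they are free topological generators of $\fs$, and the Magnus embedding finishes the proof.
\end{proof}

\subsection{Mapping tori and Dehn filling}
For $G=H\rtimes_\varphi\langle t\rangle$ we use the convention $tht^{-1}=\varphi(h)$, and we write $\mu\colon G\to\Z$ for the projection. Fix a word metric $|\cdot|$ on $H$, and let $\ell(h)$ be the least length of a conjugate of $h$ in $H$. An element $h$ \emph{grows polynomially} if $\ell(\varphi^n(h))$ is bounded by a polynomial in $n\geq0$.

The following theorem is due to Dahmani and Krishna. For free groups, the relative hyperbolicity was formulated by Gautero and Lustig and proved in \cite{DL22,Gho23}.

\begin{thm}[{\cite[Theorems 1.1 and 1.2]{DK23}}]\label{thm:DK}
Let $H$ be a torsion-free hyperbolic group and let $\varphi\in\Aut(H)$. There is a finite malnormal family of non-trivial quasiconvex subgroups of $H$, all of whose elements grow polynomially, and whose conjugacy classes are permuted by $\varphi$. The group $H\rtimes_\varphi\Z$ is hyperbolic relative to the conjugates of the suspensions of these subgroups.
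\end{thm}

By malnormality, the suspension of a member $A$ of the family is its normalizer $P$ in $H\rtimes_\varphi\Z$. It satisfies $P\cap H=A$ and $\mu(P)\neq0$.

\begin{thm}\label{thm:filling}
Let $L$ be a finitely generated group that is hyperbolic relative to $P_1,\dots,P_r$. There is a finite subset of $L\setminus\{1\}$ with the following property. Let $N_i\trianglelefteq P_i$ be subgroups that avoid this subset, and let $K$ be the normal closure in $L$ of their union. Then:
\begin{enumerate}
\item $P_i\cap K=N_i$, and $L/K$ is hyperbolic relative to the groups $P_i/N_i$;
\item there are left transversals $T_i$ of $P_iK$ in $L$ such that $K$ is the free product of the groups $gN_ig^{-1}$, for $1\leq i\leq r$ and $g\in T_i$.
\end{enumerate}
\end{thm}

Part (1) is \cite[Theorem 1.1]{Osi07}; see also \cite{GM08}. Part (2) is the Cohen--Lyndon property \cite{GMS19,Sun20}. We allow the trivial cases $r=0$ and $\{P_1,\dots,P_r\}=\{L\}$.

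We use three further standard facts \cite{Bow12,Osi06}. A hyperbolic group is hyperbolic relative to any finite malnormal family of quasiconvex subgroups. A group that is hyperbolic relative to hyperbolic subgroups is hyperbolic. Finally, if $L$ is hyperbolic relative to $P_1,\dots,P_r$, then the stabilizers of two distinct points of $\bigsqcup_iL/P_i$ have finite intersection.

\begin{thm}\label{thm:DKM}
Suppose that $S$ and $S\rtimes\Z$ are both hyperbolic. Then $S\rtimes\Z$ is virtually RTFN. If $S$ is torsion-free, then it is the free product of a free group of finite rank and finitely many closed aspherical surface groups.
\end{thm}

Indeed, Dahmani, Krishna and Mutanguha proved that $S\rtimes\Z$ is cocompactly cubulated \cite[Corollary 5.4]{DKM25}. It then virtually embeds in a right-angled Artin group by \cite{Ago13,HaW08}. The last assertion goes back to Sela \cite[Corollary 1.10]{Sel97}; see \cite[Propositions 4.1 and 5.1]{DKM25}.

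\section{Two criteria via the homology of an infinite cover}\label{sec:criteria}

\subsection{Proof of the criterion for bi-orderability}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Fix $m\geq1$ and put $V=(K_m/K_{m+1})\otimes\R$. This is a $\Gamma$-module, and we first construct a $\Gamma$-invariant order on its additive group.

For a finite set $Y\subset X$, let
\[
T_Y=\bigoplus_{\{x_1,\dots,x_m\}=Y}H_1(N_{x_1};\R)\otimes\dots\otimes H_1(N_{x_m};\R),
\]
where the sum is over all $m$-tuples whose set of entries is $Y$. Each $T_Y$ is finite-dimensional, and $H_1(K;\R)^{\otimes m}=\bigoplus_YT_Y$. Let $V_Y$ be the image of $T_Y$ under \eqref{eq:tensor}. The spaces $V_Y$ span $V$, and $\gamma V_Y=V_{\gamma Y}$ for $\gamma\in\Gamma$.

We claim that $V=\bigoplus_YV_Y$. Let $r_Y$ be the endomorphism of $K$ that is the identity on $N_x$ for $x\in Y$ and kills the other factors. It acts on $T_{Y'}$, and hence on $V_{Y'}$, as the identity if $Y'\subset Y$ and as zero otherwise. Suppose that $\sum_Y v_Y=0$ is a non-trivial relation with $v_Y\in V_Y$. Choose $Y$ minimal under inclusion with $v_Y\neq0$. Applying $r_Y$ gives $v_Y=0$, a contradiction.

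Since $\Gamma$ preserves a total order on $X$, the stabilizer $\Gamma_Y$ of a finite set $Y$ fixes it pointwise. Take tensor products of the bases in hypothesis (2), ordered lexicographically. In the resulting basis, $\Gamma_Y$ acts on $T_Y$ by triangular matrices. Their diagonal entries are products of positive numbers.

The image of the corresponding flag is, after deleting repetitions, a complete $\Gamma_Y$-invariant flag of $V_Y$. On each successive quotient, $\Gamma_Y$ acts by positive scalars. A lexicographic order adapted to this flag is therefore $\Gamma_Y$-invariant. Choose such an order for one $Y$ in each $\Gamma$-orbit, and transport it to the others.

Order the finite subsets of $X$ by declaring $Y<Y'$ when the largest element of their symmetric difference lies in $Y'$. This is a $\Gamma$-invariant total order. Call a non-zero vector $\sum_Yv_Y$ positive if $v_Y$ is positive for the largest $Y$ with $v_Y\neq0$. This defines a $\Gamma$-invariant order on $V$, and hence on its subgroup $K_m/K_{m+1}$.

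The free product $K$ is RTFN, so each non-trivial $g\in K$ lies in $K_m\setminus K_{m+1}$ for exactly one $m$. Call $g$ positive if its class in $K_m/K_{m+1}$ is positive. Exactly one of $g^{\pm1}$ is positive, and the positive elements are closed under products and under conjugation by $G$. Proposition~\ref{prop:extension} now shows that $G$ is bi-orderable.
\end{proof}

\subsection{Proof of the criterion for residual nilpotence}
The following lemma says that the part of $F$ seen by unipotent representations of the mapping torus lies in a free complete Lie algebra.

\begin{lem}\label{lem:jordan}
Let $G=F\rtimes_\varphi\langle t\rangle$ with $F$ free of finite rank. There are a free complete Lie algebra $\fl$ and a homomorphism $\iota\colon F\to\exp\fl$ with the following properties.
\begin{enumerate}
\item If $\iota(g)$ is non-trivial, then $g$ survives in a torsion-free nilpotent quotient of $G$.
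\item For every unipotent representation $\rho$ of $G$ on a space $U$, there is a Lie homomorphism $\theta\colon\fl\to\End(U)$, vanishing on some $\fl_k$, such that $\theta(\iota(g))=\log\rho(g)$ for all $g\in F$.
\end{enumerate}
\end{lem}

\begin{proof}
Embed $F$ in $\exp\ff$, where $\ff$ is the free complete Lie algebra on a basis of $F$. The quotient $\ff/\ff_k$ is the rational Mal'cev Lie algebra of $F/\gamma_kF$. Hence $\varphi$ extends to a filtered automorphism of $\ff$.

Take the multiplicative Jordan decomposition of $\varphi$ on each $\ff/\ff_k$. The semisimple parts are Lie algebra automorphisms, because $\Aut(\ff/\ff_k)$ is an algebraic group over $\Q$. They are compatible as $k$ varies, so they define an automorphism $\sigma$ of $\ff$ that commutes with $\varphi$.

By semisimplicity, each projection $\ff/\ff_{k+1}\to\ff/\ff_k$ has a $\sigma$-equivariant linear section. Composing these sections gives a $\sigma$-invariant complement $W$ to $\ff_2$ in $\ff$, and a basis of $W$ freely generates $\ff$. Write $W=W^\sigma\oplus(\sigma-1)W$. Let $\fj$ be the closed ideal generated by $(\sigma-1)W$. Then $\fl=\ff/\fj$ is the free complete Lie algebra on a basis of $W^\sigma$. Let $\iota$ be the induced homomorphism.

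The automorphism $\sigma$ acts trivially on $\fl$. So $\fj$ is also the closed ideal generated by $(\sigma-1)\ff$, and is therefore $\varphi$-invariant. The action of $\varphi$ on $\fl/\fl_k$ is unipotent, since its semisimple part is trivial. We can thus refine the lower central series of $\exp(\fl/\fl_k)$ to a finite central series on whose factors $\varphi$ acts trivially. It follows that $\exp(\fl/\fl_k)\rtimes_\varphi\Z$ is nilpotent, and it is clearly torsion-free. The natural maps from $G$ to these groups prove (1).

For (2), send each basis element $g$ of $F$ to $\log\rho(g)$. These matrices are simultaneously strictly upper triangular. We obtain a Lie homomorphism $\theta\colon\ff\to\End(U)$ that vanishes on some $\ff_k$. By the Baker--Campbell--Hausdorff formula, it sends every $g\in F$ to $\log\rho(g)$. Checking on generators gives $\theta\circ\varphi=\Ad\rho(t)\circ\theta$.

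A linear map that intertwines two automorphisms also intertwines their semisimple parts. Since $\Ad\rho(t)$ is unipotent, we get $\theta\circ\sigma=\theta$. Hence $\theta$ factors through $\fl$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nilpotent}]
Elements outside $K$ survive in torsion-free nilpotent quotients of $\Gamma$. So let $1\neq g\in K$. The group $K$ is free, and $g$ is a non-trivial reduced word in finitely many members $z_1,\dots,z_n$ of a basis.

The classes $[z_i]$ span an $n$-dimensional subspace of $H_1(K;\Q)$. Using hypothesis (2) and taking a finite direct sum, we find a unipotent module $V$ and a $\Gamma$-homomorphism $\alpha\colon H_1(K;\Q)\to V$ that is injective on this subspace.

Consider the inflation--restriction exact sequence
\[
H^1(G;V)\longrightarrow \Hom_\Gamma(H_1(K;\Q),V)\longrightarrow H^2(\Gamma;V),
\]
which is natural in $V$. Since $\Gamma$ has effaceable $H^2$, we may enlarge $V$ so that $\alpha$ maps to zero. The vectors $\alpha([z_i])$ remain independent. There is now a cocycle $\delta\colon G\to V$ with $\delta(z)=\alpha([z])$ for all $z\in K$. The formula
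\[
\rho(h)(v,a)=(hv+a\,\delta(h),\,a)
\]
defines a unipotent representation of $G$ on $V\oplus\Q$. Since $K$ acts trivially on $V$, the endomorphism $\log\rho(z_i)$ is $(v,a)\mapsto(a\,\alpha([z_i]),0)$. These $n$ endomorphisms commute and are linearly independent.

By Lemma~\ref{lem:jordan}(2) and Lemma~\ref{lem:free}, the elements $\iota(z_i)$ freely generate a free group. Hence $\iota(g)$ is non-trivial. By Lemma~\ref{lem:jordan}(1), $g$ survives in a torsion-free nilpotent quotient of $G$.
\end{proof}

\section{Applications to mapping tori}\label{sec:applications}

\subsection{Construction of the cover}

\begin{prop}\label{prop:cover}
Let $H$ be a torsion-free, residually finite hyperbolic group, and let $G=H\rtimes_\varphi\Z$. There are a finite-index subgroup $G_1\leq G$ and a normal subgroup $K$ of $G$, contained in $H\cap G_1$, such that $\Gamma=G_1/K$ has the following properties.
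\begin{enumerate}
\item[(a)] $\Gamma$ is RTFN and has effaceable $H^2$.
\item[(b)] $K=\ast_{x\in X}N_x$ with each $N_x$ finitely generated, and $\Gamma$ permutes the factors.
\item[(c)] The stabilizer of $x$ in $\Gamma$ is generated by an element $c_x$ with $\mu(c_x)>0$. The map $x\mapsto c_x$ is injective, and $c_{\gamma x}=\gamma c_x\gamma^{-1}$ for all $\gamma\in\Gamma$.
\item[(d)] The element $c_x$ acts unipotently on $M_x=H_1(N_x;\Q)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the filling.}
Let $\mathcal A$ be the set of $H$-conjugates of the subgroups in Theorem~\ref{thm:DK}. It is invariant under conjugation by $G$. Let $A_1,\dots,A_r$ represent its $G$-orbits, and let $P_i$ be the normalizer of $A_i$ in $G$. Then $G$ is hyperbolic relative to the $P_i$. Also, $H$ is hyperbolic relative to representatives of the $H$-orbits in $\mathcal A$.

Theorem~\ref{thm:filling} gives a finite set for each of these two structures. Choose a characteristic finite-index subgroup $H_0\leq H$ that avoids both sets, and put
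\[
K=\langle A\cap H_0\mid A\in\mathcal A\rangle .
\]
Since $H_0$ is normal in $G$, the group $N_i=A_i\cap H_0$ is normal in $P_i$, and $K$ is the normal closure of the $N_i$ in $G$. It is also the kernel of the corresponding filling of $H$.

Thus $\bar H=H/K$ is hyperbolic relative to finite groups. Likewise, $\bar G=G/K$ is hyperbolic relative to the groups $\bar P_i=P_i/N_i$, which are finite-by-$\Z$. So $\bar H$ and $\bar G=\bar H\rtimes\Z$ are both hyperbolic. By Theorem~\ref{thm:DKM}, $\bar G$ has a finite-index normal subgroup $\Gamma_0$ that is RTFN, and in particular torsion-free.

\emph{Step 2: the factors.}
Put $X=\bigsqcup_iG/P_iK=\bigsqcup_i\bar G/\bar P_i$. If $x$ is represented by $g\in T_i$, with $T_i$ as in Theorem~\ref{thm:filling}(2), set $N_x=gN_ig^{-1}$. Then $K=\ast_xN_x$. Each $N_x$ has finite index in a member of $\mathcal A$, so it is finitely generated and undistorted in $H$.

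For $h\in G$, write $hg=kg'p$, where $k\in K$, $p\in P_i$, and $g'\in T_i$ represents $hx$. Then $hN_xh^{-1}=kN_{hx}k^{-1}$. So $\bar G$ permutes the factors.

The stabilizer of $x$ in $\Gamma_0$ is a torsion-free subgroup of finite index in a conjugate of some $\bar P_i$. Hence $\mu$ maps it isomorphically onto a non-zero subgroup of $\Z$. Let $b_x$ be its generator with $\mu(b_x)>0$. By uniqueness, $b_{\gamma x}=\gamma b_x\gamma^{-1}$ for all $\gamma\in\bar G$.

\emph{Step 3: the eigenvalues.}
We show that the eigenvalues of $b_x$ on $M_x$ are roots of unity. Fix a norm $\|\cdot\|$ on $M_x\otimes\R$. Since $N_x$ is undistorted, there is a constant $C$ with $\|[v]\|\leq C|v|$ for all $v\in N_x$. Apply this to $v^j$, divide by $j$, and let $j\to\infty$. This gives
\[
\|[v]\|\leq C\,\ell(v)\qquad\text{for all }v\in N_x .
\]
Lift $b_x$ to an element $p\in gP_ig^{-1}$, which normalizes $N_x$, and put $k=\mu(b_x)$. For $v\in N_x$ and $n\geq0$, the element $p^nvp^{-n}$ is conjugate in $H$ to $\varphi^{kn}(v)$. Therefore
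\[
\|b_x^n[v]\|\leq C\,\ell(\varphi^{kn}(v)),
\]
and the right side is bounded by a polynomial in $n$. So all eigenvalues of $b_x$ on $M_x$ have modulus at most one. As $b_x$ acts by an invertible integer matrix, Kronecker's theorem shows that they are roots of unity.

\emph{Step 4: the finite-index subgroup.}
There are finitely many $\bar G$-orbits in $X$. Hence $\mu(b_x)$ takes finitely many values, and there is an $e\geq1$ such that every $b_x^e$ acts unipotently on $M_x$. Let $d$ be a positive common multiple of the numbers $e\mu(b_x)$. Put $\Gamma=\Gamma_0\cap\mu^{-1}(d\Z)$, and let $G_1$ be its preimage in $G$.

Property (b) was proved in Step 2. The stabilizer of $x$ in $\Gamma$ is generated by $c_x=b_x^{d/\mu(b_x)}$. This is a power of $b_x^e$, which gives (d). The equivariance in (c) follows from that of $b_x$. If $c_x=c_y$, the stabilizers of $x$ and $y$ in $\bar G$ have infinite intersection, so $x=y$. This proves (c).

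Finally, $S=\Gamma\cap\bar H$ is torsion-free and hyperbolic, and $\Gamma\cong S\rtimes\Z$ is hyperbolic and RTFN. Theorem~\ref{thm:DKM} and Proposition~\ref{prop:efface} give (a).
\end{proof}

\begin{lem}\label{lem:residual}
In the setting of Proposition~\ref{prop:cover}, the $\Gamma$-module $H_1(K;\Q)$ is residually unipotent.
\end{lem}

\begin{proof}
The module $H_1(K;\Q)=\bigoplus_xM_x$ is a direct sum, over the orbits $\Gamma x$, of the induced modules $\operatorname{Ind}_{\langle c_x\rangle}^\Gamma M_x$. It suffices to treat one of them.

Let $D$ be the nilpotent logarithm of the action of $c_x$ on $M_x$. Letting $\gamma$ act by $\exp(\mu(\gamma)D/\mu(c_x))$ extends $M_x$ to a unipotent $\Gamma$-module $M$. Hence
\[
\operatorname{Ind}_{\langle c_x\rangle}^\Gamma M_x\cong\Q[\Gamma x]\otimes M
\]
with the diagonal action. Consider a non-zero element $\sum_{i=1}^ky_i\otimes m_i$, where the points $y_i\in\Gamma x$ are distinct.

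By (a) and (c), there is a unipotent representation $\rho$ of $\Gamma$ on a space $U$ such that the matrices $\rho(c_{y_i})$ are distinct. Let $\Gamma$ act on $\End(U)$ by conjugation, and define
\[
\Psi\colon\Q[\Gamma x]\longrightarrow W=\bigoplus_{j=0}^{k-1}\End(U)^{\otimes j},\qquad
\Psi(y)=\bigl(\rho(c_y)^{\otimes j}\bigr)_{j}.
\]
The module $W$ is unipotent, and $\Psi$ is equivariant by (c).

For every polynomial $f$ on $\End(U)$ of degree less than $k$, the function $y\mapsto f(\rho(c_y))$ is a linear function of $\Psi(y)$. Such polynomials take arbitrary values at $k$ distinct points. So the vectors $\Psi(y_i)$ are linearly independent, and our element has non-zero image in the unipotent module $W\otimes M$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:cover} with $H=F$. Then $G_1\cong(F\cap G_1)\rtimes\Z$, where $F\cap G_1$ is free of finite rank and contains $K$. Part (a) and Lemma~\ref{lem:residual} are the two hypotheses of Theorem~\ref{thm:nilpotent}. Hence $G_1$ is RTFN.
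\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (1), let $G_1$ be a bi-ordered finite-index subgroup of $F\rtimes_\varphi\langle t\rangle$, and choose $k\geq1$ with $t^k\in G_1$. Conjugation by $t^k$ preserves $F\cap G_1$ and its order.

For (2), Linton proved that $G$ embeds in the mapping torus of an automorphism of a free group of finite rank \cite[Theorem 1.2]{Lin25}. Being virtually RTFN passes to subgroups. Finally, finitely generated torsion-free nilpotent groups are residually finite $p$-groups for every prime $p$ \cite{Gru57}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}]
The group $H$ has a characteristic finite-index RTFN subgroup, whose mapping torus has finite index in $H\rtimes_\varphi\Z$. So we may assume that $H$ is RTFN. It is then torsion-free and residually finite, and Proposition~\ref{prop:cover} applies.

The factors $N_x$ are RTFN because they lie in $H$. By (a), $\Gamma$ has a bi-order $\prec$. By (c), the rule
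\[
x<y\iff c_x\prec c_y
\]
defines a $\Gamma$-invariant total order on $X$. By (d), the stabilizer $\langle c_x\rangle$ acts on $H_1(N_x;\R)$ by unitriangular matrices in some basis. Theorem~\ref{thm:order} shows that $G_1$ is bi-orderable.
\end{proof}

\section{Final remarks}\label{sec:final}

The word ``virtually'' cannot be removed from Theorem~\ref{thm:main} or Theorem~\ref{thm:hyperbolic}. An automorphism that inverts a non-trivial element preserves no bi-order.

Hyperbolicity of the fiber cannot be dropped either. Let $\varphi\in\mathrm{GL}_4(\Z)$ have characteristic polynomial $\lambda^4+\lambda+1$. This polynomial has no real roots and has Galois group $S_4$. If a positive power of one root were real, the corresponding powers of all four roots would be equal. The roots would then be roots of unity, which they are not. An automorphism preserving an order on $\Z^4$ has a positive real eigenvalue, so $\Z^4\rtimes_\varphi\Z$ is not virtually bi-orderable.

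Mapping tori of injective endomorphisms of free groups need not be virtually RTFN, as the group $\langle a,t\mid tat^{-1}=a^2\rangle$ shows. This group is bi-orderable, because the eigenvalue $2$ is positive. We expect the order-theoretic half of Theorem~\ref{thm:main} to persist.

\begin{conj}
Every ascending HNN extension of a free group of finite rank is virtually bi-orderable.
\end{conj}

Our construction of the cover also uses the fact that the base of the extension is cyclic. This leaves the following question.

\begin{quest}
Is every semidirect product of two free groups of finite rank virtually bi-orderable?
\end{quest}

\end{document}
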